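\documentclass{amsart}

\title{An infinite Chang's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\ot}{ot}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\col}{Col}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\chang}{\twoheadrightarrow}
\newcommand{\rest}{\restriction}

\begin{document}

\begin{abstract}
We prove that GCH is consistent with the infinite Chang's Conjecture $(\dots,\omega_3,\omega_2,\omega_1)\chang(\dots,\omega_2,\omega_1,\omega)$, relative to the rank-into-rank axiom I2. This settles the problem of Chang's Conjecture for four or more consecutive cardinals. It also gives a single model of all instances of Chang's Conjecture among the $\omega_n$ that are not refuted by counting. We show that already the case of four cardinals cannot be obtained by lifting a 3-huge embedding.
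\end{abstract}

\maketitle

\section{Introduction}

For sequences of cardinals $\la\lambda_i\ra$ and $\la\kappa_i\ra$, the \emph{Chang's Conjecture} $\la\lambda_i\ra\chang\la\kappa_i\ra$ says that every structure on $\sup_i\lambda_i$ in a countable language has an elementary substructure $X$ with $|X\cap\lambda_i|=\kappa_i$ for all $i$. Along with saturated ideals, these principles measure how much of the behavior of huge cardinals can be brought down to the $\omega_n$.\footnote{Both subjects are surveyed in \cite{foremanhandbook}.} The one that corresponds to an $n$-huge embedding with critical sequence $\omega_1,\dots,\omega_{n+1}$ is
$$(\omega_{n+1},\dots,\omega_2,\omega_1)\chang(\omega_n,\dots,\omega_1,\omega).$$

Silver proved this consistent for $n=1$. Kunen \cite{kunen} obtained the same case together with a saturated ideal by lifting a huge embedding through a collapse. His method underlies much of the later work, including the rigid saturated ideals of Eskew \cite{rigid}. In 1982, Foreman \cite{foreman82} reached $n=2$ by lifting a 2-huge embedding. Eskew and Shioya \cite{es} simplified that construction and recorded that the case $n=3$ was still open; see also \cite{dimonte}. For two disjoint blocks of cardinals, longer Chang's Conjectures were obtained by Eskew and Hayut \cite{ehcc}. The infinite version of the displayed principle was studied by Eskew \cite{jonsson}, who showed that it is the strongest in a natural family of strengthenings of ``$\aleph_\omega$ is J\'onsson.'' We prove that it is consistent. Recall that I2 asserts the existence of a nontrivial elementary embedding of $V$ into a transitive class that includes $V_\delta$, where $\delta$ is the supremum of the critical sequence.

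\begin{theorem}
\label{main}
If ZFC+I2 is consistent, then so is ZFC+GCH together with
$$(\dots,\omega_4,\omega_3,\omega_2,\omega_1)\chang(\dots,\omega_3,\omega_2,\omega_1,\omega).$$
\end{theorem}

Every elementary substructure $X$ of a rich enough structure on $\aleph_\omega$ satisfies $|X\cap\omega_{n+1}|\le|X\cap\omega_n|^+$. Combined with an argument from \cite{jonsson}, the theorem shows that this is the only restriction on Chang's Conjectures among the $\omega_n$.

\begin{corollary}
\label{all}
In the model of Theorem \ref{main}, $\la\omega_n\ra_{n<\omega}\chang\la\omega_{\chi(n)}\ra_{n<\omega}$ holds for every $\chi:\omega\to\omega$ such that $\chi(0)=0$ and $\chi(n)\le\chi(n+1)\le\chi(n)+1$ for all $n$.
\end{corollary}

Our second theorem shows that the method of Kunen and Foreman cannot go beyond $n=2$.

\begin{theorem}
\label{nolift}
Suppose $j:V\to M$ is an elementary embedding definable in $V$, with critical sequence $\la\kappa_n:n<\omega\ra$, and $M^{\kappa_3}\subseteq M$. Suppose that in a generic extension $V[G]$, $\kappa_0$ is a cardinal and $\kappa_3=\kappa_2^+$. Then in no outer model does $j$ extend to an elementary embedding of $V[G]$ into a transitive class.
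\end{theorem}

The forcing for Theorem \ref{main} is an iteration of ordinary L\'evy collapses. The substructure is built in the ground model, with a different rank-into-rank embedding for each collapse, and none of these embeddings is lifted. In place of a lift, the induction carries along a centered set of conditions that includes the pointwise image of the generic filter. Section \ref{stepsec} shows how to carry such a set through one more collapse. Section \ref{mainsec} contains the proofs of Theorem \ref{main} and Corollary \ref{all}. In Section \ref{embsec}, we derive a generic embedding that is $n$-huge for every $n$, and we prove Theorem \ref{nolift}.

Our forcing notions are preorders. We call one \emph{$\lambda$-closed} if its descending sequences of length ${<}\lambda$ have lower bounds. We begin with a general lemma, which meets $\lambda^+$ dense sets in $\lambda$ steps. A construction of this kind for a normal measure appears in work of Benhamou and Goldberg \cite[Section 3]{bg}.

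\begin{lemma}
\label{diamond}
Suppose $\kappa<\theta$ are infinite cardinals, $\kappa$ is regular, $\theta^\kappa=\theta$, and $2^\theta=\theta^+=\lambda$. Let $k:V\to M$ be the ultrapower by a countably complete ultrafilter on a set $I$ of size $\theta$, and suppose $M^\theta\subseteq M$ and $k(\kappa)>\theta$. If $M$ satisfies that $\mathbb C$ is a $\lambda$-closed forcing of size $\le k(\lambda)$, then some descending $\lambda$-sequence in $\mathbb C$ meets every dense subset of $\mathbb C$ that belongs to $M$.
\end{lemma}

\begin{proof}
We may assume that $\mathbb C=[x\mapsto\mathbb C_x]$, where each $\mathbb C_x$ is a preorder on a subset of $\lambda$. Since $|I|<\lambda$, the set $k[\lambda]$ is cofinal in $k(\lambda)$. Let $S=\lambda\cap\cof(\kappa)$. By Gregory's theorem \cite[Theorem 23.2]{jech}, the equations $\theta^\kappa=\theta$ and $2^\theta=\lambda$ imply $\diamondsuit(S)$. So there are sets $A_\xi\subseteq I\times\xi$ for $\xi\in S$ such that for every $A\subseteq I\times\lambda$, stationarily many $\xi\in S$ satisfy $A\cap(I\times\xi)=A_\xi$. Let $D_\xi=[x\mapsto\{\alpha:(x,\alpha)\in A_\xi\}]$.

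We define a descending sequence $\la c_\xi:\xi<\lambda\ra$. Its initial segment of length $\xi$ will be in $M$, so we can let $b_\xi$ be the least ordinal that is a lower bound for this segment in $\mathbb C$. If $\xi\in S$ and $b_\xi$ has an extension in $D_\xi$, let $c_\xi$ be such an extension. Otherwise let $c_\xi=b_\xi$.

Let $D=[x\mapsto D^x]$, where each $D^x$ is dense in $\mathbb C_x$. As $|I|=\theta^{<\kappa}=\theta$, for each $\eta<\lambda$ there is $\eta^*<\lambda$ such that $c_\eta<k(\eta^*)$ as ordinals, and for all $x\in I$:
\begin{enumerate}
\item Every element of $\mathbb C_x\cap\eta$ has an extension in $D^x\cap\eta^*$.
\item Every subset of $\mathbb C_x\cap\eta$ of size ${<}\kappa$ that has a lower bound has one in $\mathbb C_x\cap\eta^*$.
\end{enumerate}
Take $\xi\in S$ closed under $\eta\mapsto\eta^*$ such that $A_\xi=\{(x,\alpha):\alpha\in D^x\cap\xi\}$. Since $\cf(\xi)=\kappa$, (1) and (2) hold with $\xi$ in place of both $\eta$ and $\eta^*$. In $M$, the set $\{c_\eta:\eta<\xi\}$ is a subset of $\mathbb C\cap k(\xi)$ of size ${<}k(\kappa)$. By \L o\'s's theorem, $b_\xi\in\mathbb C\cap k(\xi)$, and $b_\xi$ has an extension in $D\cap k(\xi)=D_\xi$. Hence $c_\xi\in D$.
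\end{proof}

\section{One more collapse}
\label{stepsec}

We take $\col(\mu,\theta)$ to be the set of sequences from $\theta$ of length ${<}\mu$, ordered by end-extension. A set of conditions is \emph{centered} if each of its finite subsets has a lower bound. Suppose $V_\delta\models\mathrm{ZFC}$, $\mathbb P\in Y\prec V_\delta$, and $G\subseteq\mathbb P$ is generic over $V$. Then $Y[G]=\{\tau^G:\tau\in Y\}$ is elementary in $V_\delta[G]$. We call $G$ \emph{$Y$-generic} if it meets $D\cap Y$ for every dense $D\subseteq\mathbb P$ in $Y$, or equivalently, if $Y[G]\cap V=Y$. Here is the inductive step of our construction.

\begin{theorem}
\label{step}
Suppose $V_\delta\models\mathrm{ZFC}$, $j:V_\delta\to V_\delta$ is elementary, and $\ran j\subseteq Y\prec V_\delta$. Let $\nu<\theta<\delta$ be infinite cardinals with $2^\nu=\nu^+$ and $\theta^\nu=\theta$, and put $\mu=\nu^+$ and $\lambda=\theta^+$. Let $\mathbb R\in V_\delta$ be a forcing of size $\le\nu$, and let $\mathbb P=\mathbb R*\dot{\col}(\mu,\theta)$. Assume that $\theta,\mathbb P\in Y$ and:
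\begin{enumerate}[(a)]
\item $j(\nu)^\theta=j(\nu)$, and for every sequence $\la r_\alpha:\alpha<\theta\ra$ in $j(\mathbb R)$, there are pairwise incompatible $r'_\alpha\le r_\alpha$.
\item Every element of $Y$ belongs to $j(Z)$ for some $Z\in V_\delta$ of size $\le\nu$.
\item $|Y\cap j(\theta)|\le\theta$.
\item For every $\lambda$-closed forcing $\mathbb C\in Y$ of size $\le j(\mu)$, there is a chain $K\subseteq\mathbb C\cap Y$ that meets every dense subset of $\mathbb C$ in $Y$.
\end{enumerate}
Let $G*g\subseteq\mathbb P$ be generic over $V$ and $Y$-generic. Suppose there is a centered set $F_0\in Y[G*g]$ of size ${<}\lambda$ with $j[G]\subseteq F_0\subseteq j(\mathbb R)$.

Then in $V[G*g]$, every $t\in\col(\lambda,j(\theta))\cap Y[G*g]$ has an extension $t^*$ with the following property. If $g'\subseteq\col(\lambda,j(\theta))$ is generic over $V[G*g]$ and $t^*\in g'$, then $Y[G*g][g']\cap V=Y$, and there is a centered set $H\in Y[G*g][g']$ with $j[G*g]\subseteq H\subseteq j(\mathbb P)$.
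\end{theorem}

As in \cite{rigid}, we use Laver's termspace forcing and the uniqueness of the L\'evy collapse. If $\dot{\mathbb S}$ is an $\mathbb R$-name for a forcing, then $T(\mathbb R,\dot{\mathbb S})$ consists of names for elements of $\dot{\mathbb S}$, one from each class under forced equality, with $\sigma\le\tau$ iff $1\Vdash\sigma\le\tau$. It is $\mu$-closed whenever $\dot{\mathbb S}$ is forced to be. We take $\mathbb R\times T(\mathbb R,\dot{\mathbb S})$ as the underlying set of $\mathbb R*\dot{\mathbb S}$. A \emph{dense embedding} is a map that preserves order and incompatibility and has dense range. The next lemma goes back to McAloon.\footnote{A proof that does not assume separativity is in \cite[Section 2.1]{dense}.}

\begin{lemma}
\label{folk}
Suppose $\lambda$ is regular, $\gamma>\lambda$ is a cardinal, and $\mathbb Q$ is a $\lambda$-closed forcing of size $\gamma$ that forces $|\gamma|=\lambda$. Then there is a dense embedding from a dense subset of $\col(\lambda,\gamma)$ into $\mathbb Q$.
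\end{lemma}

Assume the hypotheses of Theorem \ref{step}. We will describe a copy $\mathbb Q$ of $\col(\lambda,j(\theta))$ whose generic filter gives a centered subset of $j(\mathbb P)$.

Let $T=T(\mathbb R,\dot{\col}(\mu,\theta))$. It is $\mu$-closed, and it has size $\theta$ because $\theta^\nu=\theta$. Thus $j(T)$ is $j(\mu)$-closed and has size $j(\theta)$ in $V$. Let $\mathbb B$ be the Boolean completion of $j(\mathbb R)$, as computed in $V$. We identify conditions of $j(\mathbb R)$ with their images in $\mathbb B$, and we call a subset of $\mathbb B$ centered if its finite meets are nonzero. Note that $|\mathbb B|\le 2^{j(\nu)}=j(\mu)$. By (a), we have $\lambda\le j(\nu)$ and $j(\mu)^\theta=j(\mu)$. For $F\subseteq\mathbb B$ and $\sigma,\tau\in j(T)$, write $F\vdash\sigma\le\tau$ if the meet of some finite subset of $F$ is below the Boolean value $\|\sigma\le\tau\|$.

In $V[G*g]$, let $\mathbb A$ be the set of pairs $(F,c)$ such that $F$ is a centered subset of $\mathbb B$, $F_0\subseteq F$, $|F|<\lambda$, and $c\in\col(\lambda,j(\mu))$. Order it by reverse inclusion in both coordinates. Let $\mathbb Q$ have underlying set $\mathbb A\times j(T)$, and put
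$$(F',c',\sigma')\le(F,c,\sigma)\quad\text{iff}\quad(F',c')\le_{\mathbb A}(F,c)\text{ and }F'\vdash\sigma'\le\sigma.$$
This is a preorder, and it belongs to $Y[G*g]$. There are at most $j(\mu)^\theta=j(\mu)$ nice $\mathbb P$-names for elements of $\mathbb A$, so $|\mathbb Q|=j(\theta)$.

A descending sequence in $\mathbb Q$ need not lie in $V$, but the last coordinate of a lower bound must be a name from $V$. We deal with this by a device from the construction of good ultrafilters \cite{keisler}.

\begin{claim}
\label{closed}
$\mathbb Q$ is $\lambda$-closed in $V[G*g]$.
\end{claim}

\begin{proof}
Let $\la(F^\alpha,c^\alpha,\sigma^\alpha):\alpha<\gamma\ra$ be descending, where $0<\gamma<\lambda$, and let $F=\bigcup_\alpha F^\alpha$. Since $|\mathbb P|\le\theta$, there are sets $S\subseteq\mathbb B$ and $\Sigma\subseteq j(T)$ in $V$, of size $\le\theta$ there, such that $F\subseteq S$ and every $\sigma^\alpha$ is in $\Sigma$.

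In $V$, consider all pairs $(s,\sigma)$ where $s$ is a finite subset of $S$ with nonzero meet and $\sigma\in\Sigma$. By (a), we can assign to them pairwise incompatible conditions $r_{s,\sigma}\le\bigwedge s$. By mixing, there is $\sigma^*\in j(T)$ such that $r_{s,\sigma}\Vdash\sigma^*=\sigma$ for every such pair.

In $V[G*g]$, let $F^*=F\cup\{\|\sigma^*\le\sigma^\alpha\|:\alpha<\gamma\}$. To see that $F^*$ is centered, let $s\subseteq F$ be finite and let $\alpha_0<\dots<\alpha_n<\gamma$. After enlarging $s$ within $F$, we may assume that $\bigwedge s\le\|\sigma^{\alpha_n}\le\sigma^{\alpha_m}\|$ for all $m\le n$. Then $r_{s,\sigma^{\alpha_n}}$ is below $\bigwedge s$ and below each $\|\sigma^*\le\sigma^{\alpha_m}\|$. So $(F^*,\bigcup_\alpha c^\alpha,\sigma^*)$ is a condition, and it is a lower bound for the sequence.
\end{proof}

\begin{claim}
\label{collapses}
$\mathbb Q$ forces $|j(\theta)|=\lambda$.
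\end{claim}

\begin{proof}
The second coordinate collapses $j(\mu)$ to $\lambda$. Given a generic filter, relate $\eta<j(\mu)$ to $\alpha<j(\theta)$ if the filter contains some $(F,c,\sigma)$ with $1\Vdash_{j(\mathbb R)}\sigma(\eta)=\alpha$. This relation is a partial function, because the first coordinate of a common extension of two such conditions is centered. Since $|j(\mathbb R)|<j(\mu)$, for every $\sigma\in j(T)$ there is $\eta<j(\mu)$ that is forced to exceed the length of $\sigma$. We can then extend $\sigma$ in $j(T)$ so that it takes any prescribed value at $\eta$. By genericity, the partial function is onto $j(\theta)$.
\end{proof}

\begin{claim}
\label{generic}
In $V[G*g]$, there is a directed set $L\subseteq\mathbb Q\cap Y[G*g]$ such that:
\begin{enumerate}
\item $L$ meets every dense open subset of $\mathbb Q$ in $Y[G*g]$.
\item If $\tau\in T$ and $\tau^G\in g$, then $j(\tau)$ is the last coordinate of a member of $L$.
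\end{enumerate}
\end{claim}

\begin{proof}
Choose a $\mathbb P$-name in $Y$ for $F_0$ that is forced by $1$ to be a centered subset of $j(\mathbb R)$ of size ${<}\lambda$. Let $\dot{\mathbb A},\dot{\mathbb Q}\in Y$ be the corresponding names. The termspace $\mathbb C=T(\mathbb P,\dot{\mathbb A})$ is $\lambda$-closed and has size $\le j(\mu)$, and we may take it in $Y$. Let $K\in V$ be a chain given by (d), and put
$$L=\{(a^{G*g},j(\tau)):a\in K,\ \tau\in T,\ \tau^G\in g\}.$$
Then $L\subseteq Y[G*g]$, and (2) holds. If $\tau_0^G$ and $\tau_1^G$ are in $g$, then they are comparable, say $\tau_1^G\le\tau_0^G$. Some $r\in G$ forces this, and $j(r)\in F_0$, so $F_0\vdash j(\tau_1)\le j(\tau_0)$. As $K$ is a chain, it follows that $L$ is directed.

For (1), let $\dot D\in Y$ be forced by $1$ to be a dense open subset of $\dot{\mathbb Q}$. We work in $V$. Let
$$D^*=\{(a,\sigma)\in\mathbb C\times j(T):1\Vdash_{\mathbb P}(a,\check\sigma)\in\dot D\}.$$
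This set belongs to $Y$ and is open in the product order.

We check that $D^*$ is dense. Let $(a,\sigma_0)$ be given, and enumerate $\mathbb P$ as $\la p_\alpha:\alpha<\theta\ra$. We build a descending sequence $\la\sigma_\alpha:\alpha\le\theta\ra$ in $j(T)$, using $\theta<j(\mu)$ at limit stages. Given $\sigma_\alpha$, find $p'_\alpha\le p_\alpha$ and $\sigma\in j(T)$ such that $p'_\alpha$ forces that for some $a'$, the pair $(a',\sigma)$ is in $\dot D$ and extends $(a,\sigma_\alpha)$. Let $\sigma_{\alpha+1}$ be the $j(\mathbb R)$-name that evaluates to $\sigma$ if $\sigma$ extends $\sigma_\alpha$, and to $\sigma_\alpha$ otherwise. Then $\sigma_{\alpha+1}\le\sigma_\alpha$ in $j(T)$. Since $\|\sigma\le\sigma_\alpha\|\le\|\sigma_{\alpha+1}=\sigma\|$, any $a'$ as above also satisfies $(a',\sigma_{\alpha+1})\le_{\mathbb Q}(a',\sigma)$. Thus every $p'_\alpha$ forces that there is $a'\le a$ with $(a',\sigma_\theta)\in\dot D$. The $p'_\alpha$ form a dense set, so the maximal principle gives $a'\le a$ in $\mathbb C$ with $(a',\sigma_\theta)\in D^*$.

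Next we show that the set
$$\Delta=\{\tau\in T:(\exists a\in K)\ (a,j(\tau))\in D^*\}$$
is dense in $T$. By (b), we have $(\mathbb C,D^*)\in j(Z)$ for some $Z$ of size $\le\nu$. We may assume that each member of $Z$ is a pair $(\mathbb C',D')$, where $\mathbb C'$ is a forcing of size $\le\mu$ and $D'$ is dense in $\mathbb C'\times T$. Let $\tau\in T$. Since $T$ is $\mu$-closed, we can build a descending sequence $\vec\tau=\la\tau_\xi:\xi<\mu\ra$ below $\tau$ that fulfills the following requirements, of which there are at most $\mu$: for each $(\mathbb C',D')\in Z$ and each $a\in\mathbb C'$, there are $a'\le a$ and $\xi<\mu$ with $(a',\tau_\xi)\in D'$. By the elementarity of $j$, the set
$$E=\{a\in\mathbb C:(\exists\eta<j(\mu))\ (a,j(\vec\tau)_\eta)\in D^*\}$$
is dense in $\mathbb C$. It belongs to $Y$, so there is $a\in K\cap E$, and there is a witness $\eta\in Y$ for $a\in E$. By (b) and the regularity of $\mu$, there is $\xi<\mu$ with $\eta<j(\xi)$. Then $j(\tau_\xi)\le j(\vec\tau)_\eta$, and so $\tau_\xi\in\Delta$.

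It follows that $\mathbb R\times\Delta$ is a dense subset of $\mathbb P$ in $V$. So there is $\tau\in\Delta$ with $\tau^G\in g$. If $a\in K$ witnesses $\tau\in\Delta$, then $(a^{G*g},j(\tau))\in L\cap\dot D^{G*g}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
Work in $V[G*g]$, and let $t$ be given. The cone below $t$ is isomorphic to $\col(\lambda,j(\theta))$. By Lemma \ref{folk} and Claims \ref{closed} and \ref{collapses}, there is a dense embedding $d:C\to\mathbb Q$, where $C$ is a dense subset of this cone. We can take $d\in Y[G*g]$. Let
$$\bar L=\{s\in C\cap Y[G*g]:(\exists q\in L)\ q\le d(s)\}.$$
The members of $\bar L$ are pairwise compatible, because $L$ is directed. Since $|C|=j(\theta)$ and $Y[G*g]\cap j(\theta)=Y\cap j(\theta)$, (c) implies $|\bar L|<\lambda$. Moreover, $\bar L$ meets every dense $E\subseteq C$ in $Y[G*g]$. Indeed, $L$ contains some $q$ in the dense open set generated by $d[E]$, and by elementarity there is $s\in E\cap Y[G*g]$ with $q\le d(s)$.

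Thus $t^*=\bigcup\bar L$ is a condition extending $t$. Let $g'$ be generic with $t^*\in g'$. Then $g'$ meets every dense set of $Y[G*g]$ inside $Y[G*g]$, and therefore $Y[G*g][g']\cap V=Y$.

Let $L^*\in Y[G*g][g']$ be the filter on $\mathbb Q$ generated by $d[g'\cap C]$. We have $L\subseteq L^*$. For if $q\in L$, then $\bar L$ meets the dense set of $s\in C$ such that $d(s)\le q$ or $d(s)\perp q$, and the second alternative is impossible for $s\in\bar L$. Define
$$H=\{(r,\sigma)\in j(\mathbb R)\times j(T):r\in F\text{ for some }(F,c,\sigma)\in L^*\}.$$
Then $H\in Y[G*g][g']$. Since $j[G]\subseteq F_0$, Claim \ref{generic}(2) gives $j[G*g]\subseteq H$.

Finally, let $(r_0,\sigma_0),\dots,(r_n,\sigma_n)\in H$, and let $(F,c,\sigma)\in L^*$ extend witnesses for all of them. The meet of some finite subset of $F$ is below each $r_m$ and each $\|\sigma\le\sigma_m\|$. This meet is nonzero, so there is $r\in j(\mathbb R)$ that extends each $r_m$ and forces each $\sigma\le\sigma_m$. Then $(r,\sigma)$ is a common extension in $j(\mathbb P)$. Hence $H$ is centered.
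\end{proof}

\section{Consecutive cardinals}
\label{mainsec}

Let $\pi:V\to M$ witness I2. Let $\la\kappa_n:n<\omega\ra$ be its critical sequence, and let $\delta=\sup_n\kappa_n$. The following facts are standard:\footnote{See \cite[Section 24]{kanamori}.} each $\kappa_n$ is inaccessible, $V_{\kappa_n}\prec V_\delta$, $\pi(V_\delta)=V_\delta$, and $V_\delta$ is a model of ZFC in which $\kappa_0$ is supercompact.

Let $\rho_n=\beth_{\kappa_n^+}$, so that $\kappa_n<\rho_n<\kappa_{n+1}$ and $\rho_n^{\kappa_n}=\rho_n$. By Solovay's theorem \cite[Theorem 20.8]{jech}, GCH holds at every singular strong limit cardinal above a strongly compact cardinal. Applying this in $V_\delta$, we get $2^{\rho_n}=\rho_n^+$. Put
$$\theta_i=\rho_{2^i-1}\quad\text{and}\quad\lambda_i=\theta_i^+.$$
Then $\theta_i<\kappa_{2^i}$, $2^{\theta_i}=\lambda_i$, and $\theta_{i+1}^{\theta_i}=\theta_{i+1}$. Define
$$\mathbb P_0=\col(\omega,\theta_0),\qquad\mathbb P_{i+1}=\mathbb P_i*\dot{\col}(\lambda_i,\theta_{i+1}),$$
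and let $\mathbb P_\omega$ be the limit with full support. Using nice names, we have $|\mathbb P_i|=\theta_i$ and $\mathbb P_i\in H_{\lambda_i}$. The rest of the iteration is $\lambda_i$-closed in $V^{\mathbb P_i}$. Hence $\mathbb P_\omega$ forces that $\lambda_i=\omega_{i+1}$, that $\delta=\aleph_\omega$, and that GCH holds below $\aleph_\omega$. We write $G_i$ for the generic filter on $\mathbb P_i$.

\begin{theorem}
\label{forces}
$\mathbb P_\omega$ forces that every $f:\delta^{<\omega}\to\delta$ has a closed set $X$ such that $\lambda_0\subseteq X\subseteq\delta$ and $|X\cap\lambda_{i+1}|=\lambda_i$ for all $i<\omega$.
\end{theorem}

To build $X$, we first reflect $\pi$ repeatedly and compose the results, as in Laver's work on inverse limits \cite{laver}.

\begin{lemma}
\label{embeddings}
For every countable $A\subseteq V_\delta$, there are elementary embeddings $j_i:V_\delta\to V_\delta$ for $i\ge0$ and $k_i:V_\delta\to V_\delta$ for $i\ge1$ such that:
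\begin{enumerate}
\item $A\subseteq\ran j_i$, and $j_i(\kappa_n)=\kappa_{n+2^i}$ for all $n$.
\item $j_i=k_i\circ j_{i-1}$, and $k_i\rest V_{\kappa_n}\in\ran j_{i-1}$ for all sufficiently large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an elementary $e:V_\delta\to V_\delta$ a \emph{shift} if $e(\kappa_n)=\kappa_{n+1}$ for all $n$. We first show that every countable $A\subseteq V_\delta$ is included in the range of a shift. Consider the set of all elementary maps $e:V_{\kappa_n}\to V_{\kappa_{n+1}}$, for $n<\omega$, such that $e(\kappa_m)=\kappa_{m+1}$ for $m<n$ and $\pi(A)\cap V_{\kappa_{n+1}}\subseteq\ran e$. This set belongs to $M$. Since $\pi(A)=\pi[A]$, the maps $\pi\rest V_{\kappa_n}$ form a strictly increasing $\omega$-chain in it. By the absoluteness of well-foundedness, $M$ also has such a chain. Its union is a shift whose range includes $\pi(A)$. The assertion about $A$ now follows from the elementarity of $\pi$.

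Put $A_0=A$. Given $A_n$, choose a shift $e_n$ with $A_n\subseteq\ran e_n$, and let $A_{n+1}=e_n^{-1}[A_n]$. Then $j_i=e_0\circ e_1\circ\dots\circ e_{2^i-1}$ satisfies (1). For $i\ge1$, let $m=2^{i-1}$ and $h=e_m\circ\dots\circ e_{2m-1}$, so that $j_i=j_{i-1}\circ h$. Each $j_{i-1}(h\rest V_{\kappa_n})$ is an elementary map from $V_{\kappa_{n+m}}$ to $V_{\kappa_{n+2m}}$. Let $k_i$ be the union of these maps. Then $k_i$ is elementary, and $k_i(j_{i-1}(x))=j_{i-1}(h(x))=j_i(x)$ for all $x\in V_\delta$.
\end{proof}

Fix such embeddings. Since $j_i(\rho_n)=\rho_{n+2^i}$, we have
$$j_i(\theta_i)=\theta_{i+1},\qquad j_i(\lambda_i)=\lambda_{i+1},\qquad j_i(\kappa_0)>\lambda_i.$$
For $i\ge1$, let $\bar I_i$ be the set of sequences from $\theta_{i-1}$ of length ${<}\kappa_0$. It has size $\theta_{i-1}$. Let $I_i=j_{i-1}(\bar I_i)$ and $u_i=k_i\rest\theta_i$. As $\theta_i<j_i(\kappa_0)$, we have $u_i\in k_i(I_i)=j_i(\bar I_i)$. Define
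\begin{align*}
Y_0&=\{j_0(f)(\alpha):f\in V_\delta\text{ is a function on }\theta_0\text{ and }\alpha<\theta_1\},\\
Y_i&=\{k_i(f)(u_i):f\in Y_{i-1}\text{ is a function on }I_i\}\qquad(i\ge1).
\end{align*}
The set $Y_0$ is the usual hull of $\ran j_0\cup\theta_1$. It is elementary in $V_\delta$, and $|Y_0\cap\lambda_1|\le\lambda_0^{\theta_0}\cdot\theta_1=\theta_1$. Adjoining a small parameter to the range of an embedding, and bounding what it generates, is in the spirit of \cite{hayut} and \cite{ehcc}.

\begin{lemma}
\label{hulls}
For each $i\ge1$:
\begin{enumerate}
\item $\ran j_i\subseteq Y_i\prec V_\delta$, and $Y_i\subseteq Y_{i-1}$.
\item If $z\in Y_{i-1}\cap H_{\lambda_i}$, then $z\in Y_i$ and $k_i\rest z\in Y_i$.
\item Every element of $Y_i$ belongs to $j_i(Z)$ for some $Z\in V_\delta$ of size $\le\theta_{i-1}$.
\item $|Y_i\cap\theta_{i+1}|=\theta_i$ and $|Y_i\cap\lambda_{i+1}|=\lambda_i$.
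\item For every $\lambda_i$-closed forcing $\mathbb C\in Y_i$ of size $\le j_i(\lambda_{i-1})$, there is a chain $K\subseteq\mathbb C\cap Y_i$ that meets every dense subset of $\mathbb C$ in $Y_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on $i$, writing $k,I,u,\theta,\lambda$ for $k_i,I_i,u_i,\theta_i,\lambda_i$.

(1) We have $I\in Y_{i-1}$. Constant functions and the identity function show that $k[Y_{i-1}]\cup\{u\}\subseteq Y_i$, so $\ran j_i\subseteq Y_i$. Given a formula $\varphi$ and functions $f_1,\dots,f_n\in Y_{i-1}$ on $I$, there is $f\in Y_{i-1}$ such that $f(x)$ witnesses $\exists y\,\varphi(y,f_1(x),\dots,f_n(x))$ in $V_\delta$ whenever there is a witness. So $Y_i\prec V_\delta$ by the Tarski--Vaught test. Since $Y_{i-1}$ contains $\theta$ and arbitrarily large restrictions of $k$, we have $Y_i\subseteq Y_{i-1}$.

(2) The set $z$ is coded by some $x\subseteq\theta$ in $Y_{i-1}$, and $x=\{\alpha<\theta:u(\alpha)\in k(x)\}$ is in $Y_i$. So $z\in Y_i$. If $z\ne\emptyset$, take a surjection $b:\theta\to z$ in $Y_{i-1}$. Then $b\in Y_i$ by what we have just shown. The equation $k(b(\alpha))=k(b)(u(\alpha))$ defines $k\rest z$ from parameters in $Y_i$.

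(3) and (4). Let $Z_0=\theta_0$ and $E_0=\theta_1$, and let
$$Z_i=Z_{i-1}\times\bar I_i,\qquad E_i=\{(k(s),u):s\in E_{i-1}\}\subseteq j_i(Z_i).$$
Then $|Z_i|=\theta_{i-1}$ and $|E_i|=\theta_1$. We have $k(j_{i-1}(f)(s))(u)=j_i(f)(k(s))(u)$. It follows inductively that every element of $Y_i$ has the form $j_i(f)(s)$, where $f\in V_\delta$ is a function on $Z_i$ and $s\in E_i$. Such an element lies in $j_i(\ran f)$, which proves (3). If it is an ordinal below $j_i(\gamma)$, then we may take $f:Z_i\to\gamma$. For $\gamma\in\{\theta,\lambda\}$, this gives $|Y_i\cap j_i(\gamma)|\le\gamma^{\theta_{i-1}}\cdot\theta_1=\gamma$. The reverse inequality holds because $j_i[\gamma]\subseteq Y_i$.

(5) Let $\kappa=j_{i-1}(\kappa_0)=\kappa_{2^{i-1}}$. Then $\kappa<\theta$, $\theta^\kappa=\theta=|I|$, $k(\kappa)>\theta$, and $k(\lambda)=j_i(\lambda_{i-1})$. Let $k':V_\delta\to M'$ be the ultrapower by $\{S\subseteq I:u\in k(S)\}$, computed in $V_\delta$. The map $\psi([f])=k(f)(u)$ is an elementary embedding of $M'$ into $V_\delta$, and $\psi\circ k'=k$. Its range $N$ includes $Y_i$. Since $\ran k\cup\{u\}\subseteq N$, we have $\theta+1\subseteq N$, so $\psi$ fixes all ordinals $\le\theta$.

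Suppose $\la f_\alpha:\alpha<\theta\ra\in V_\delta$ is a sequence of functions on $I$, and let $f(x)=\la f_{x(\beta)}(x):\beta\in\dom x\ra$. Then $k(f)(u)=\la k(f_\alpha)(u):\alpha<\theta\ra$. Thus $M'$ is closed under $\theta$-sequences in $V_\delta$. In particular, $\psi(\lambda)=\lambda$. We can therefore apply Lemma \ref{diamond} in $V_\delta$ to $k'$ and $\psi^{-1}(\mathbb C)$. Taking the pointwise image under $\psi$, we obtain a chain $K'\subseteq\mathbb C\cap N$ that meets every dense subset of $\mathbb C$ in $N$.

For large $n$, the set $N_n=\{k(f)(u):f\in V_{\kappa_n},\ \dom f=I\}$ equals $N\cap V_{k(\kappa_n)}$. So it contains every element and every subset of $\mathbb C$ that lies in $N$. It is definable from $k\rest V_{\kappa_n}$, $I$ and $\theta$, which are in $Y_{i-1}$. By elementarity, $N_n\in Y_{i-1}$, $N_n\cap Y_{i-1}\subseteq Y_i$, and we can choose $K'\in Y_{i-1}$. Let $K=K'\cap Y_{i-1}$. Then $K\subseteq Y_i$. If $D\in Y_i$ is dense in $\mathbb C$, then $K'\cap D$ is a nonempty member of $Y_{i-1}$, so $K\cap D\ne\emptyset$.
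\end{proof}

\begin{proof}[Proof of Theorem \ref{forces}]
Let $p\in\mathbb P_\omega$, and let $\dot f$ name a function from $\delta^{<\omega}$ to $\delta$. The part of the iteration after $\mathbb P_i$ adds no subsets of $\theta_i$. So any condition can be strengthened, without changing its coordinates $\le i$, to force that $\dot f\cap(\theta_i^{<\omega}\times\theta_i)=\dot f_i$ for some $\mathbb P_i$-name $\dot f_i\in V_\delta$. If we do this for $i=0,1,2,\dots$ in turn, each coordinate changes only finitely often. We may thus assume that $p$ forces all these equations.

Apply Lemma \ref{embeddings} to the set $A$ consisting of all $\theta_i$, $\mathbb P_i$, $p(i)$ and $\dot f_i$, and form the models $Y_i$. Each of them includes $A$. For $i\ge1$, consider the following statement about $V[G_i]$:
\begin{enumerate}
\item[$(*)_i$] $G_i$ is $Y_{i-1}$-generic, and there is a centered set $H\in Y_{i-1}[G_i]$ such that $j_{i-1}[G_{i-1}]\subseteq H\subseteq j_{i-1}(\mathbb P_{i-1})$.
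\end{enumerate}
We construct $q\le p$, one coordinate at a time, so that $q\rest(i+1)\in\mathbb P_i$ forces $(*)_i$.

Let $q\rest2=p\rest2$. Both $\mathbb P_1$ and the set of functions from $\theta_0$ to $\theta_1$ are members of $Y_0$ of size $\theta_1$, so they are subsets of $Y_0$. Hence $G_1$ is always $Y_0$-generic, and $j_0\rest\theta_0\in Y_0$. Therefore $H=j_0[G_0]$ witnesses $(*)_1$.

Now suppose $(*)_i$ holds in $V[G_i]$, with witness $H$. We verify the hypotheses of Theorem \ref{step} for
$$j=j_i,\quad Y=Y_i,\quad\nu=\theta_{i-1},\quad\theta=\theta_i,\quad\mathbb R=\mathbb P_{i-1},\quad\mathbb P=\mathbb P_i.$$
Hypotheses (b), (c) and (d) are given by Lemma \ref{hulls}. For (a), note that $j_i(\theta_{i-1})=\rho_n$ for some $n\ge2^i$. Then $\theta_i<\kappa_n$, so $\rho_n^{\theta_i}=\rho_n$. Suppose we are given $\theta_i$ many conditions in $j_i(\mathbb P_{i-1})$. Their first coordinates are finite sequences from $j_i(\theta_0)$, which is a cardinal above $\theta_i$. Append to each of these sequences an ordinal that occurs in none of them, using a different ordinal each time. The resulting conditions are pairwise incompatible.

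By Lemma \ref{hulls}, $Y_i$ and $Y_{i-1}$ have the same intersection with $H_{\lambda_i}$. So they contain the same elements and subsets of $\mathbb P_i$, and $G_i$ is $Y_i$-generic. The forcing $j_{i-1}(\mathbb P_{i-1})$ is in $Y_{i-1}\cap H_{\lambda_i}$, and so is some nice name for $H$. By Lemma \ref{hulls}(2), the set $F_0=k_i[H]$ belongs to $Y_i[G_i]$. It is a centered subset of $j_i(\mathbb P_{i-1})$ of size ${<}\lambda_i$, and it includes $j_i[G_{i-1}]$.

Theorem \ref{step} now gives an extension $t^*$ of $t=p(i+1)^{G_i}$ that forces $(*)_{i+1}$. Let $q(i+1)$ be a name that is forced by $q\rest(i+1)$ to be such an extension. This completes the construction of $q$.

Let $X=\delta\cap\bigcap_iY_i$. By Lemma \ref{hulls}(1) and (2), $X\cap\lambda_{i+1}=Y_i\cap\lambda_{i+1}$ for all $i$. Force with $\mathbb P_\omega$ below $q$. For $i\ge1$, Lemma \ref{hulls}(4) gives $|X\cap\lambda_{i+1}|=\lambda_i$. The set $X\cap\lambda_1$ includes $\theta_1$ and has size $\theta_1$ in $V$, so it has size $\lambda_0$ in the extension. Finally, let $x\in X^{<\omega}$, and choose $i\ge1$ such that $x\in\theta_i^{<\omega}$ and $f(x)<\theta_i$. Then $x\in Y_{i-1}$, and $(*)_i$ implies that
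$$f(x)=\dot f_i^{G_i}(x)\in Y_{i-1}[G_i]\cap\theta_i=Y_{i-1}\cap\theta_i\subseteq X.$$
So $X$ is closed under $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Force with $\mathbb P_\omega$ and then with $\col(\omega,\lambda_0)$. In the resulting model, $\lambda_0$ is countable, $\lambda_n=\omega_n$ for $n\ge1$, and GCH holds below $\aleph_\omega$. In $V^{\mathbb P_\omega}$, let $\dot f$ be a $\col(\omega,\lambda_0)$-name for a function from $\delta^{<\omega}$ to $\delta$, and enumerate $\col(\omega,\lambda_0)$ as $\la r_\alpha:\alpha<\lambda_0\ra$. Let $f'(\la\alpha\ra^\frown x)$ be the value that $r_\alpha$ forces for $\dot f(x)$ if there is one, and let $f'$ be $0$ elsewhere. Apply Theorem \ref{forces} to $f'$. The resulting set $X$ includes $\lambda_0$, so it is forced to be closed under $\dot f$. Since $\omega\subseteq X$, a single function can code all the Skolem functions of a given structure. This proves the infinite Chang's Conjecture. The standard class iteration that forces GCH from $\aleph_\omega$ onward is $\aleph_{\omega+1}$-closed, so it preserves this principle.
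\end{proof}

For completeness, we include the argument from \cite{jonsson} that yields the other instances.

\begin{proof}[Proof of Corollary \ref{all}]
First we show that for each $m$, every structure $\mathfrak A$ on $\aleph_\omega$ has an elementary substructure $X\supseteq\omega_m$ with $|X\cap\omega_{n+1}|=\omega_n$ for all $n\ge m$. Take $N\prec H_{\aleph_{\omega+1}}$ with $\mathfrak A\in N$ and $|N\cap\omega_{n+1}|=\omega_n$ for all $n$. Let $N'=\{f(\alpha):f\in N,\ \alpha\in\omega_m\cap\dom f\}$. Then $N\cup\omega_m\subseteq N'\prec H_{\aleph_{\omega+1}}$, and $\sup(N'\cap\omega_{m+1})=\sup(N\cap\omega_{m+1})$. So $|N'\cap\omega_{m+1}|=\omega_m$. Since $|N'\cap\omega_{n+1}|\le|N'\cap\omega_n|^+$ for all $n$, the set $X=N'\cap\aleph_\omega$ is as desired.

Now let $\chi$ and $\mathfrak A$ be given, where $\mathfrak A$ has Skolem functions. We build substructures $\aleph_\omega=X_0\supseteq X_1\supseteq\cdots$ such that $X_{n+1}\cap\omega_n=X_n\cap\omega_n$ and $|X_n\cap\omega_{n+l}|=\omega_{\chi(n)+l}$ for all $n$ and $l$. If $\chi(n+1)=\chi(n)+1$, let $X_{n+1}=X_n$. Otherwise let $m=\chi(n)$, and take a bijection $b:X_n\to\aleph_\omega$ that maps each $X_n\cap\omega_{n+l}$ onto $\omega_{m+l}$. Apply the previous paragraph to the image of $\mathfrak A\rest X_n$ under $b$, and let $X_{n+1}$ be the preimage of the result. Then $\bigcap_nX_n$ is an elementary substructure of $\mathfrak A$ whose intersection with each $\omega_n$ has size $\omega_{\chi(n)}$.
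\end{proof}

\section{Generic embeddings}
\label{embsec}

We use the following facts about Woodin's stationary tower, which are proved in \cite{larson}. Let $\gamma$ be a Woodin cardinal, and let $S\in V_\gamma$ be a stationary set of subsets of $\bigcup S$. Forcing with the tower of height $\gamma$ below $S$ adds an elementary embedding $j:V\to M\subseteq V[G]$ such that $j[\bigcup S]\in j(S)$ and $M$ is closed under ${<}\gamma$-sequences in $V[G]$.

\begin{corollary}
\label{genhuge}
Suppose I2 holds at $\delta$ and there is a Woodin cardinal above $\delta$. Then there is a forcing extension $W$ such that, in some generic extension $W[G]$, there is an elementary $j:W\to M$ with the following properties:
\begin{enumerate}
\item The critical point of $j$ is $\omega_1^W$, and $j(\omega_n^W)=\omega_{n+1}^W$ for all $n\ge1$.
\item $M$ is closed under $\aleph_\omega^W$-sequences in $W[G]$.
\end{enumerate}
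In particular, $\omega_1$ is generically $n$-huge in $W$ for every $n$, with consecutive cardinals as its critical sequence.
\end{corollary}

\begin{proof}
Let $W$ be the extension by $\mathbb P_\omega*\dot{\col}(\omega,\lambda_0)$. This forcing is small, so it preserves the Woodin cardinal. Work in $W$. Suppose $N\prec H_{\aleph_{\omega+1}}$ and $|N\cap\omega_{n+1}|=\omega_n$ for all $n$. For $n\ge1$, each proper initial segment of $N\cap\omega_{n+1}$ has size at most $|N\cap\omega_n|=\omega_{n-1}$. Hence the set
$$S=\{X\subseteq\aleph_\omega:X\cap\omega_1\in\omega_1\text{ and }\ot(X\cap\omega_{n+1})=\omega_n\text{ for all }n\ge1\}$$
is stationary. Force with the tower below $S$. The statement $j[\aleph_\omega]\in j(S)$ says that the critical point is $\omega_1$, and that $j(\omega_n)=\ot(j[\omega_{n+1}])=\omega_{n+1}$ for $n\ge1$.
\end{proof}

By Theorem \ref{nolift}, such an embedding never extends a 3-huge embedding of a ground model. The idea of the proof is that, over the ground model, any set that collapses the cardinals between $\kappa_1$ and $\kappa_2$ must also collapse those between $\kappa_0$ and $\kappa_1$. A third level of hugeness reflects to give a set that does not.

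\begin{proof}[Proof of Theorem \ref{nolift}]
Suppose $j$ extends to an elementary $j:V[G]\to N$, where $N$ is transitive. Then $M\subseteq N$, so $j\rest\kappa_3\in N$. It follows that every $A\subseteq\kappa_3$ in $V[G]$ belongs to $N$, since $A=\{\alpha<\kappa_3:j(\alpha)\in j(A)\}$.

In $V$, fix $E\subseteq\kappa_2$ with $V_{\kappa_2}\subseteq L[E]$. Then $j(E)\in V$ and $V_{\kappa_3}\subseteq L[j(E)]$. In particular, $E$ and $j\rest\kappa_2$ are in $L[j(E)]$. Let $\mathcal A$ be the collection of all $A\subseteq\kappa_2$ in $V[G]$ such that $L[A]$ has no cardinals in the interval $(\kappa_1,\kappa_2)$. We claim that the following hold in $V[G]$:
\begin{enumerate}
\item If $A\in\mathcal A$, then $L[E,A]$ has no cardinals in $(\kappa_0,\kappa_1)$.
\item If $A\in\mathcal A$ and $\alpha<\kappa_0$, then there is $e:\kappa_1\to\kappa_2$ in $L[E]$ such that, with $B=e^{-1}[A]$, the model $L[B]$ has no cardinals in $(\kappa_0,\kappa_1)$, and $L[E,B]$ has a cardinal in $(\alpha,\kappa_0)$.
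\end{enumerate}
For (1), the model $L[j(E),j(A)]$ contains $j\rest\kappa_2$, and hence it contains $A$. So it has no cardinals in $(\kappa_1,\kappa_2)$, and (1) follows by elementarity. For (2), it suffices to verify in $N$ the image under $j$ of the assertion about $A$ and $\alpha$. Take $e=j\rest\kappa_2$. Then $e^{-1}[j(A)]=A$, and $L[A]$ has no cardinals in $(\kappa_1,\kappa_2)$. Moreover, $\kappa_0\in(\alpha,\kappa_1)$ is a cardinal of $L[j(E),A]$, because this model is included in $V[G]$.

Since $\kappa_3=\kappa_2^+$ in $V[G]$, there is $A\subseteq\kappa_3$ in $V[G]$ such that $L[A]$ has no cardinals in $(\kappa_2,\kappa_3)$. Then $A\in N$, and so $A\in j(\mathcal A)$. The image of the whole statement (2) under $j$ holds in $N$, and we apply it to this $A$ and to $\alpha=\kappa_0$. We obtain $e:\kappa_2\to\kappa_3$ in $L[j(E)]$ such that, with $B=e^{-1}[A]$, the model $L[B]$ has no cardinals in $(\kappa_1,\kappa_2)$, and $L[j(E),B]$ has a cardinal in $(\kappa_0,\kappa_1)$. As $e\in V$, we have $B\in V[G]$, and thus $B\in\mathcal A$. But $L[E,B]\subseteq L[j(E),B]$, so $L[E,B]$ has a cardinal in $(\kappa_0,\kappa_1)$. This contradicts (1).
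\end{proof}

\end{document}
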